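\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\ind}{\mathbf 1}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\Om}{\Omega}

\title{Resolvents, iterated logarithms and the finite-horizon values of stochastic games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
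We determine, up to a vanishing error, the total value of a finite zero-sum stochastic game with $N$ stages. It is a periodic sequence plus a finite linear combination of powers of $N,\log N,\log\log N,\dots$ with rational exponents in $(0,1]$, and every such expression occurs. This resolves the $O(\log N)$ error term in the expansion of Bewley and Kohlberg (1976).
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

In a stochastic game, as defined by Shapley \cite{Sh}, two players with opposite interests repeatedly choose actions which determine both a stage payoff and the law of the next state. The two basic ways of evaluating a play are to discount the payoffs at some rate $\la$, and to add them over $N$ stages. We denote the corresponding vectors of values, with one coordinate for each of the $n$ states, by $v_\la$ and $V_N$. The usual $N$-stage average value is $V_N/N$.

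The discounted values are well understood, because they solve algebraic equations. Bewley and Kohlberg \cite{BKa} showed that $v_\la$ is a Puiseux series near $\la=0$. Attia and Oliu-Barton \cite{AOB} combined the kernels of Shapley and Snow \cite{SS} with multiparameter eigenvalue problems to obtain one explicit \emph{characterising polynomial} for each coordinate. From it they derived the Puiseux expansion, a speed of convergence and a method for computing the limit $v_0$ exactly.

The finite-horizon values are given instead by a recursion $V_{N+1}=\Psi(V_N)$, and much less is known about them. In a second paper, Bewley and Kohlberg \cite{BKb} proved that for some integer $M$ and some vectors $c_i$,
\begin{equation}\label{BK}
V_N=\sum_{i=1}^M c_i\,N^{i/M}+O(\log N).
\end{equation}
The error can indeed be of order $\log N$. As far as we know, \eqref{BK} has remained the best general result since 1976. It does not say whether the error is a multiple of $\log N$ plus a bounded term, whether it can oscillate, or whether $V_{N+1}-V_N$ settles down. Nor does it tell whether the total value from a given state stays bounded.

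The answers are known when $\Psi$ is piecewise affine, as it is for Markov decision processes and games with perfect information. Then $V_N-Nv_0$ is bounded, by Kohlberg's theorem on invariant half-lines \cite{Ko}, and it is asymptotically periodic; see Schweitzer and Federgruen \cite{SF} for one player, and \cite{LN} for the periodicity theory of nonexpansive maps. With simultaneous moves, invariant half-lines need not exist.

In this paper we replace $O(\log N)$ by $o(1)$ for every stochastic game. The error in \eqref{BK} turns out to have the same form as the main term, with $\log N$ in place of $N$. The next error has that form in $\log\log N$, and so on. The process stops after at most $n$ rounds, and what remains is asymptotically periodic.

The argument runs as follows. We compare the recursion with the differential equation $x'+A(x)=0$, where $A=\Id-\Psi$. The resolvents of $A$ are discounted values, so their coordinates have characterising polynomials. These polynomials yield a short proof of \eqref{BK} which is valid for a wide class of operators. After subtracting the main term and changing time to $\log t$, we obtain in the limit a new operator of the same class. Its graph is invariant under strictly more translations than that of $A$, which is why the process stops. Finally, we show that the bounded remainder can move on only finitely many time scales, and we rule out persistent motion on each of them.

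\subsection{Main results}

Set $\ell_0(t):=t$ and $\ell_{r+1}(t):=\log\ell_r(t)$, for $t$ large enough.

\paragraph{Result 1.} \emph{For every stochastic game with $n$ states there exist an integer $M\geq1$, vectors $c_{r,i}\in\R^n$ and a periodic sequence $(\pi_N)$ in $\R^n$ such that}
\begin{equation}\label{main}
V_N=\sum_{r=0}^{n-1}\sum_{i=1}^{M}c_{r,i}\,\ell_r(N)^{i/M}+\pi_N+o(1).
\end{equation}
\emph{The least period of $(\pi_N)$ is at most $\binom{n}{\lfloor n/2\rfloor}$. If the payoffs and the transition probabilities are rational, the $c_{r,i}$ are algebraic, and an algorithm computes $M$ and the $c_{r,i}$ exactly.}

\paragraph{Result 2.} \emph{The description \eqref{main} is tight in the following sense.}
\begin{itemize}
\item[$(i)$] \emph{For every $n$ there is a game with $n$ states in which $\ell_{n-1}(N)$ has a nonzero coefficient.}
\item[$(ii)$] \emph{Let $h$ be any finite real linear combination of the functions $\ell_r^{\,\ga}$, with $r\geq0$ and $\ga\in\Q\cap(0,1]$, and let $(\pi_N)$ be any real periodic sequence. Then some state $k$ of some stochastic game satisfies $V_N^k=h(N)+\pi_N+o(1)$.}
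\end{itemize}
Together, Results 1 and 2 characterise the sequences of finite-horizon values up to $o(1)$. The expansion comes from a theorem which does not mention games.

\paragraph{Result 3.} \emph{Let $T:\R^n\to\R^n$ be semi-algebraic and nonexpansive for some norm. There is a function $U(t)=\sum_{r=0}^{n}\sum_{i=1}^Mc_{r,i}\,\ell_r(t)^{i/M}$ such that, for every $z\in\R^n$:}
\begin{itemize}
\item[$(i)$] \emph{The sequence $T^N(z)-U(N)$ is bounded.}
\item[$(ii)$] \emph{If the norm is the sup-norm, this sequence is a periodic sequence plus $o(1)$.}
\end{itemize}

\paragraph{Comments}
\begin{itemize}
\item By Result 1, each of the sequences $V_N^k$, $V_N^k-Nv_0^k$ and $V_N^k-V_N^l$ tends to $+\infty$, tends to $-\infty$, or is asymptotically periodic. For rational data one can decide which case holds. Moreover, if $p$ is a period of $(\pi_N)$, then $V_{N+p}-V_N\to p\,v_0$.
\item The proof also describes strategies which lose at most $\ep$ in \emph{total} payoff, whatever the horizon (Section \ref{sec:strat}).
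\item Result 3 applies to any model with a semi-algebraic dynamic programming operator. Examples are the minmax values of multiplayer stochastic games, and Markov decision processes with compact semi-algebraic data. For such operators, the convergence of $T^N(z)/N$ is due to Neyman \cite{Ne} and to Bolte, Gaubert and Vigeral \cite{BGV}.
\item Several ideas are borrowed. Looking for an approximate solution of the recursion is the method of \cite{BKb}, and the equation $x'+A(x)=0$ was related to $V_N$ by Vigeral \cite{Vi}. The stabilisation of degrees in Section \ref{sec:first} adapts the Newton polygon method; see \cite{GS} for differential equations. Bounds on the number of growth scales by a dimension are familiar from Hardy fields \cite{Ro}. The passage to limit curves in Section \ref{sec:conv} is in the spirit of \cite{BH,BP}.
\end{itemize}

\subsection{Outline of the paper and notation}

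Section 2 presents the three ingredients: stochastic games, semi-algebraic functions of iterated logarithms, and accretive operators. Section 3 constructs the unbounded part of the expansion and proves Result 3$(i)$. Section 4 treats the bounded part and proves Result 3$(ii)$ and the expansion \eqref{main}. Section 5 deals with tightness (Result 2), exact computation and strategies. One construction is left to the Appendix.

\paragraph{Notation.}
\begin{itemize}
\item $z^k$ is the $k$-th coordinate of a vector $z$, and $T^N$ is the $N$-th iterate of a map $T$.
\item $\ind$ is the vector of ones, and $\ind_C$ is the indicator of $C$.
\item $\val(G)$ is the value of the matrix game $G$, in which the row player maximises.
\item $\|\cdot\|$ is an arbitrary norm in Sections 2 and 3, and the sup-norm $\|\cdot\|_\infty$ afterwards.
\item Statements about functions of $t$ are meant for all large $t$, and limits are taken as $t\to\infty$.
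\end{itemize}

\section{Preliminaries}

\subsection{Stochastic games}

A stochastic game has states $1,\dots,n$, finite action sets $I^k$ and $J^k$ in each state $k$, payoffs $g(k,i,j)$ and transition probabilities $q(l\,|\,k,i,j)$. At each stage the players observe the past and choose their actions simultaneously. Player 1 maximises, and Player 2 minimises, the expected sum of the first $N$ payoffs. The vector of values is $V_N=\Psi^N(0)$, where
$$\Psi(z)^k:=\val\Big(g(k,i,j)+\sum\nolimits_{l}q(l\,|\,k,i,j)\,z^l\Big)_{i\in I^k,\,j\in J^k}.$$
The map $\Psi$ is order-preserving and satisfies $\Psi(z+s\ind)=\Psi(z)+s\ind$ for $s\in\R$. Maps with these two properties are called \emph{topical}. They are nonexpansive for the sup-norm.

\begin{example}\label{ex}
State 1 is absorbing with payoff $1$. The payoffs in states 2 and 3 are, respectively,
$$\begin{pmatrix}0&-1\\-1&-1^{\to1}\end{pmatrix}
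\qquad\text{and}\qquad
\begin{pmatrix}0&-1&0\\-2&-2^{\to1}&-3\\-1&-1&-1^{\to2}\end{pmatrix}.$$
An arrow indicates a move to another state; otherwise the state does not change. We will see in Section \ref{sec:tight} that
$$V_N^2=-\log N+O(1),\qquad V_N^3=-2\log N-\log\log N+O(1).$$
\end{example}

\subsection{Semi-algebraic functions and iterated logarithms}

A set is \emph{semi-algebraic} if it is a finite Boolean combination of sets defined by polynomial inequalities, and a map is semi-algebraic if its graph is. We use the following standard facts \cite{BCR}.
\begin{itemize}
\item[$(S1)$] A set defined from semi-algebraic sets by a first-order formula is semi-algebraic. In particular, $\Psi$ is semi-algebraic.
\item[$(S2)$] A real semi-algebraic function of $t$ is either zero for large $t$, or equivalent to $c\,t^\ga$ with $c\neq0$ and $\ga\in\Q$.
\item[$(S3)$] If $F$ is a real semi-algebraic function, there is a nonzero polynomial $P$ with $P(x,F(x))=0$ for all $x$ in its domain. If the domain is $\R^m$, then $F$ is $C^1$ outside a proper algebraic subset.
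\end{itemize}

\begin{definition}
A \emph{germ} is a function $t\mapsto F(\ell_0(t),\dots,\ell_r(t))$, considered for large $t$, where $r\geq0$ and $F$ is a semi-algebraic map on $\R^{r+1}$ with real or vector values. A germ $h$ is \emph{integrable} if $\int^\infty\|h(t)\|\,dt<\infty$.
\end{definition}

A semi-algebraic function of germs is a germ, and so is $h(\log t)$ if $h$ is a germ. Distinct monomials in $\ell_0,\dots,\ell_r$ have distinct orders of growth, so a nonzero polynomial in these functions is eventually nonzero. It follows that a real germ has an eventually constant sign. By $(S3)$ and the chain rule, it also follows that a germ is eventually $C^1$ and that its derivative is a germ. Hence real germs are eventually monotone. We will use the following consequences freely.
\begin{itemize}
\item Every real germ has a limit in $[-\infty,+\infty]$.
\item The derivative of a bounded germ is integrable.
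\item For any integer $p\geq1$, a germ $h$ is integrable if and only if $\sum_m\|h(pm)\|<\infty$.
\end{itemize}

The next notion replaces invariant half-lines.

\begin{definition}
An \emph{almost invariant curve} of a semi-algebraic map $T:\R^n\to\R^n$ is a germ $x$ such that $x(t)=O(t)$ and $T(x)-x-x'$ is integrable.
\end{definition}

\begin{lemma}\label{track}
If $T$ is nonexpansive and $x$ is an almost invariant curve of $T$, then $T^N(z)-x(N)$ is bounded for every $z$.
\end{lemma}

\begin{proof}
Since $x=O(t)$, the limit of $x'$ is finite, so $x''$ is integrable. For $s>0$,
\begin{equation}\label{taylor}
\|x(t+s)-x(t)-s\,x'(t)\|\leq s\int_t^{t+s}\|x''\|.
\end{equation}
Thus $d_N:=\|T(x(N))-x(N+1)\|$ is summable. The distance $\|T^N(z)-x(N)\|$ increases by at most $d_N$ from $N$ to $N+1$.
\end{proof}

\subsection{Accretive operators and nonexpansive maps}

A set $A\subset\R^n\times\R^n$ is \emph{accretive} if
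$$\|x-\bar x\|\leq\|x-\bar x+\rho(a-\bar a)\|\qquad\text{for all }(x,a),(\bar x,\bar a)\in A\text{ and }\rho>0.$$
It is \emph{m-accretive} if, in addition, $\{x+a:(x,a)\in A\}=\R^n$. In this case $A$ is closed, and for every $t>0$ and $w\in\R^n$ there is a unique $(x,a)\in A$ with $x+ta=w$. The \emph{resolvent} $R_t(w):=x$ is nonexpansive in $w$; see \cite[Chapter 3]{Ba}. The \emph{domain} of $A$ is its projection on the first factor. If $T:\R^n\to\R^n$ is nonexpansive, the graph of $\Id-T$ is m-accretive.

\begin{remark}\label{disc}
Let $A$ be the graph of $\Id-\Psi$ and let $\la=1/(1+t)$. Then $v:=R_t(w)/t$ solves $v=\la w/t+\la\Psi\big((1-\la)v/\la\big)$. This is Shapley's equation for the $\la$-discounted game with payoffs $g(k,i,j)+w^k/t$. So the polynomials of \cite{AOB} give an algebraic equation for each coordinate of $R_t(w)$. We need such equations for other semi-algebraic operators too, and there we take them from $(S3)$.
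\end{remark}

We rely on two known theorems. Let $B$ be m-accretive and let $D$ be the closure of its domain. A continuous map $y:[0,\infty)\to D$ is a \emph{trajectory} of $B$ if, for all $(a,b)\in B$, $\rho>0$ and $0\leq s_1\leq s_2$,
\begin{equation}\label{traj}
\|y(s_2)-a\|-\|y(s_1)-a\|\leq\frac1\rho\int_{s_1}^{s_2}\big(\|y(s)-a-\rho b\|-\|y(s)-a\|\big)\,ds.
\end{equation}
Letting $\rho$ decrease to $0$, one sees that trajectories are the integral solutions of $y'+B(y)\ni0$ in the sense of B\'enilan.

\begin{theorem}[B\'enilan \cite{Be}; see {\cite[Section 4.1]{Ba}}]\label{benilan}
Two trajectories $y,\bar y$ of an m-accretive set satisfy $\|y(s)-\bar y(s)\|\leq\|y(0)-\bar y(0)\|$ for all $s\geq0$.
\end{theorem}

The second theorem is specific to the sup-norm. Part $(i)$ goes back to Weller and Nussbaum, among others; see \cite[Chapter 4]{LN}. Part $(ii)$ is due to Lemmens and Scheutzow \cite{LS}.

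\begin{theorem}\label{period}
\begin{itemize}
\item[$(i)$] There is an integer $p\geq1$, depending only on $n$, with the following property. If $\Om\subset\R^n$ is compact and $F:\Om\to\Om$ is nonexpansive for the sup-norm, then $(F^{pm}(y))_m$ converges for every $y\in\Om$.
\item[$(ii)$] A periodic orbit of a topical map on $\R^n$ has at most $\binom n{\lfloor n/2\rfloor}$ points.
\end{itemize}
\end{theorem}

\begin{remark}\label{onto}
If $F$ in $(i)$ is onto, then $F^p=\Id$. Indeed, the maps $F^{pm}$ are equicontinuous, so they converge uniformly. Since they are onto, $\sup_\Om\|F^p-\Id\|=\sup_\Om\|F^{p(m+1)}-F^{pm}\|\to0$.
\end{remark}

\section{The unbounded part of the expansion}

Throughout this section, $A$ is a semi-algebraic m-accretive set with resolvents $R_t$. A \emph{Puiseux polynomial} is a finite sum $u(t)=\sum_\ga c_\ga t^\ga$ with $c_\ga\in\R^n$ and $\ga\in\Q\cap(0,1]$.

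\subsection{From characterising polynomials to a first approximation}\label{sec:first}

The differential inclusion $(u,-u')\in A$ is equivalent to $u=R_t(u-tu')$. We first solve this equation up to a bounded error. The useful feature is that $u\mapsto u-tu'$ multiplies $t^\ga$ by $1-\ga\in[0,1)$.

\begin{proposition}\label{first}
There is a Puiseux polynomial $u$ such that $R_t\big(u(t)-tu'(t)\big)-u(t)$ is bounded.
\end{proposition}

\begin{proof}
\emph{Construction.} Start with $u_0=0$. Given $u_m$, set $w_m:=u_m-tu_m'$. If $R_t(w_m)-u_m$ is bounded, stop. Otherwise, by $(S2)$, it has exact order $t^{\ga_m}$ for some rational $\ga_m>0$. We have $\ga_0\leq1$, since $R_t(x+ta)=x$ for $(x,a)\in A$ gives $R_t(0)=O(t)$. Assuming $\ga_m\leq1$, define
$$L_m(z):=\lim_{t\to\infty}t^{-\ga_m}\big(R_t(w_m+t^{\ga_m}z)-u_m\big),\qquad z\in\R^n.$$
The limit exists because the expression is bounded and semi-algebraic in $t$. The map $L_m$ is nonexpansive and $L_m(0)\neq0$. By the contraction principle there is a unique $c_m$ with
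$$c_m=L_m\big((1-\ga_m)c_m\big),$$
and $c_m\neq0$. Set $u_{m+1}:=u_m+c_mt^{\ga_m}$. Then $w_{m+1}=w_m+(1-\ga_m)c_mt^{\ga_m}$, so $R_t(w_{m+1})-u_{m+1}=o(t^{\ga_m})$. Thus either the construction stops, or $\ga_{m+1}<\ga_m$.

Suppose that it never stops. Let $\Gamma_m$ be the additive group generated by $1,\ga_0,\dots,\ga_{m-1}$. We will show that $\ga_m\in\Gamma_m$ for all large $m$. All the $\ga_m$ then have a common denominator, which is impossible for a strictly decreasing sequence in $(0,1]$.

\emph{Degrees stabilise.} Fix a coordinate $k$. By $(S1)$ and $(S3)$ there is a nonzero polynomial $P^k$ with $P^k(t,w,R_t(w)^k)=0$ for all $t>0$ and $w\in\R^n$. For $Z=(z,y)\in\R^n\times\R$, set
$$F_m(Z):=P^k(t,\,w_m+z,\,u_m^k+y).$$
This is a nonzero polynomial in $Z$. Its coefficients are finite linear combinations of powers of $t$ with exponents in $\Gamma_m$. Hence there are $e_m\in\Q$ and a nonzero real polynomial $H^k_m$ such that
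$$t^{-e_m}F_m(t^{\ga_m}Z)\longrightarrow H_m^k(Z)$$
coefficient by coefficient. Passing to the limit in the equation of $R_t$ gives
\begin{equation}\label{Hzero}
H_m^k\big(z,L_m(z)^k\big)=0\qquad\text{for all }z\in\R^n.
\end{equation}

Put $C:=((1-\ga_m)c_m,\,c_m^k)$ and write $H_m^k(C+Z)=\sum_\alpha h_\alpha Z^\alpha$. Let $\nu$ be the least total degree $|\alpha|$ with $h_\alpha\neq0$. Since $F_{m+1}(Z)=F_m(t^{\ga_m}C+Z)$, the coefficient of $Z^\alpha$ in $F_{m+1}(t^{\ga_{m+1}}Z)$ is
$$t^{\,e_m-|\alpha|(\ga_m-\ga_{m+1})}\,\big(h_\alpha+o(1)\big).$$
All coefficients with $|\alpha|>\nu$ are therefore negligible compared with some coefficient of degree $\nu$. It follows that
$$\deg H_{m+1}^k\leq\nu\leq\deg H_m^k.$$
So the degrees are eventually equal to a constant $d$. For large $m$ we get $\nu=d$, that is, $H_m^k(Z)=h(Z-C)$ for a homogeneous polynomial $h$ of degree $d$. As there are finitely many coordinates, this holds for all $k$ once $m$ is large.

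\emph{No new denominator appears.} Take such an $m$, write $\ga=\ga_m$ and $c=c_m$, and suppose that $\ga\notin\Gamma_m$. If $Z^\alpha$ occurs in $H_m^k$, then $e_m-|\alpha|\ga\in\Gamma_m$. So $H_m^k$, which has degree $d$, has no term of degree $d-1$. The part of degree $d-1$ of $h(Z-C)$ is minus the derivative of $h$ in the direction $C$. This derivative thus vanishes, and $H_m^k$ is invariant under translations along $C$. By \eqref{Hzero}, for all $k$, $z$ and $s\in\R$,
$$H_m^k\Big(z,\;L_m\big(z+s(1-\ga)c\big)^k-s\,c^k\Big)=0.$$
Choose $z$ such that none of the $n$ univariate polynomials $H_m^k(z,\cdot)$ is identically zero. The second argument above is continuous in $s$ and takes finitely many values, so it is constant. Hence $L_m(z+(1-\ga)c)=L_m(z)+c$. As $L_m$ is nonexpansive, $\|c\|\leq(1-\ga)\|c\|$, which contradicts $c\neq0$.
\end{proof}

\subsection{Passing to logarithmic time}

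Fix $u$ as in Proposition \ref{first}. If $x(t)=u(t)+y(\log t)$, the inclusion $(x,-x')\in A$ becomes $(y,-y')\in A_t$, where
$$A_t:=\big\{\big(x-u(t),\;t\,(a+u'(t))\big):(x,a)\in A\big\}.$$
The set $A_t$ is m-accretive. It equals $\{(Q_t(z),z-Q_t(z)):z\in\R^n\}$, where
$$Q_t(z):=R_t\big(u(t)-tu'(t)+z\big)-u(t).$$
By the choice of $u$, the semi-algebraic function $t\mapsto Q_t(z)$ is bounded, so it has a limit $Q(z)$. The maps $Q_t$ being nonexpansive, the convergence is uniform on compact sets.

\begin{definition}
The \emph{derived operator} of $A$, with respect to $u$, is $A^\sharp:=\{(Q(z),z-Q(z)):z\in\R^n\}$.
\end{definition}

The derived operator may be multivalued even if $A$ is not. This is why we work with accretive sets rather than maps.

\begin{lemma}\label{derived}
\begin{itemize}
\item[$(i)$] Every point of $A^\sharp$ is a limit of points of $A_t$ as $t\to\infty$. Conversely, any limit of points of $A_t$ along a sequence $t\to\infty$ lies in $A^\sharp$.
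\item[$(ii)$] $A^\sharp$ is semi-algebraic and m-accretive.
\item[$(iii)$] There is $\delta>0$ such that, for large $t$, $\|Q_t(z)-Q(z)\|_\infty\leq t^{-\delta}$ whenever $\|z\|_\infty\leq t^\delta$.
\end{itemize}
\end{lemma}

\begin{proof}
$(i)$ The first assertion holds by definition. If $(y_t,b_t)\in A_t$ tends to $(y,b)$, then $y_t=Q_t(y_t+b_t)$ tends to $Q(y+b)$, so $(y,b)\in A^\sharp$.

$(ii)$ The set $A^\sharp$ is semi-algebraic by $(S1)$ and accretive by $(i)$. The sums of its two components cover $\R^n$.

$(iii)$ For $\rho\geq1$, let $\tau(\rho)$ be the infimum of those $\tau\geq1$ such that $\|Q_t(z)-Q(z)\|_\infty\leq1/\rho$ for all $t\geq\tau$ and $\|z\|_\infty\leq\rho$. This function is finite and semi-algebraic. By $(S2)$ there is $\delta>0$ with $\tau(\rho)<\rho^{1/\delta}$ for large $\rho$. Take $\rho=t^\delta$.
\end{proof}

\subsection{The number of logarithms}

Consider the linear space of directions along which $A$ is invariant:
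$$E(A):=\{e\in\R^n\times\R^n:\ A+se=A\text{ for all }s\in\R\}.$$
We say that $A$ has an \emph{invariant line} if there are $x_0,\chi\in\R^n$ with $(x_0+t\chi,-\chi)\in A$ for all $t\in\R$. The idea of the next lemma is that invariance under shifts of time turns, in the limit, into invariance under a new translation.

\begin{lemma}\label{dim}
One has $\dim E(A)\leq n$. If $A$ has no invariant line, then $\dim E(A^\sharp)>\dim E(A)$.
\end{lemma}

\begin{proof}
Let $E_1:=\{x:(x,0)\in E(A)\}$, and let $E_2$ be the projection of $E(A)$ on the second factor. Then $\dim E(A)=\dim E_1+\dim E_2$. We claim that
\begin{equation}\label{transv}
E_1\cap E_2=\{0\}.
\end{equation}
If $c\in E_1$ and $(x,c)\in E(A)$, then $(x-sc,c)\in E(A)$ is a difference of two points of $A$. Accretivity with $\rho=s$ gives $\|x-sc\|\leq\|x\|$ for all $s>0$, so $c=0$. This proves \eqref{transv}, and hence $\dim E(A)\leq n$.

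The set $A_t$ is invariant under translation by $(x,0)$ for $x\in E_1$, and by $(x/t,a)$ for $(x,a)\in E(A)$. By Lemma \ref{derived}$(i)$, $E_1\times E_2\subset E(A^\sharp)$. It remains to find one more direction. Let $\chi$ be the coefficient of $t$ in $u$.

Suppose first that $\chi\in E_1$ and $u(t)=t\chi$. Then $u-tu'=0$, and $R_t(0)-t\chi$ tends to $x_0:=Q(0)$. The point $(R_t(0),-R_t(0)/t)$ lies in $A$, and hence so does $(R_t(0)-t\chi,-R_t(0)/t)$. In the limit, $(x_0,-\chi)\in A$. Since $\chi\in E_1$, this gives an invariant line, so the case is excluded.

Set $\tilde u:=u$ if $\chi\notin E_1$, and $\tilde u(t):=u(t)-t\chi$ if $\chi\in E_1$. In both cases $\tilde u\neq0$, $\tilde u''=u''$, and
$$A_t=\big\{\big(x-\tilde u(t),\;t\,(a+u'(t))\big):(x,a)\in A\big\}.$$
Let $c\,t^\ga$ be the leading term of $\tilde u$, and put $e:=(c,(1-\ga)c)$. Then $e\notin E_1\times E_2$. If $\ga=1$ this is because $c=\chi\notin E_1$, and if $\ga<1$ it follows from \eqref{transv}.

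Fix $s\in\R$ and let $t^*:=t-s\,t^{1-\ga}/\ga$. Then $t^*/t\to1$. Since $\tilde u'=(\ga c+o(1))\,t^{\ga-1}$ and $u''=(\ga(\ga-1)c+o(1))\,t^{\ga-2}$,
$$\tilde u(t)-\tilde u(t^*)\to sc,\qquad t^*\big(u'(t^*)-u'(t)\big)\to s(1-\ga)c.$$
Let $(y,b)\in A^\sharp$ be the limit of $(y_t,b_t)\in A_t$. The point
$$\Big(y_t+\tilde u(t)-\tilde u(t^*),\ \ \frac{t^*}{t}\,b_t+t^*\big(u'(t^*)-u'(t)\big)\Big)$$
belongs to $A_{t^*}$ and tends to $(y,b)+se$. By Lemma \ref{derived}$(i)$, $e\in E(A^\sharp)$.
\end{proof}

\subsection{Almost invariant curves}

\begin{theorem}\label{curve}
Let $d:=n-\dim E(A)$. There exist germs $x,a$ and Puiseux polynomials $u_0,\dots,u_d$ such that
$$(x(t),a(t))\in A,\qquad x'+a\text{ is integrable},\qquad x(t)=\sum_{r=0}^du_r(\ell_r(t))+O(1).$$
\end{theorem}

\begin{proof}
We argue by induction on $d$. If $A$ has an invariant line, take $x=x_0+t\chi$ and $a=-\chi$. This covers $d=0$, by Lemma \ref{dim} applied to $A$ and to $A^\sharp$.

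Otherwise the induction hypothesis applies to $A^\sharp$. It gives germs $(y(s),b(s))\in A^\sharp$ such that $y'+b$ is integrable and $y(s)=\sum_{r=0}^{d-1}u_{r+1}(\ell_r(s))+O(1)$, where some $u_r$ may be zero. As $y=O(s)$, the germ $y'$ is bounded, and so is $b$. Thus $z:=y+b$ satisfies $z(s)=O(s)$ and $Q(z(s))=y(s)$. By Lemma \ref{derived}$(iii)$, the germ
$$\ep(t):=Q_t\big(z(\log t)\big)-y(\log t)$$
is $O(t^{-\delta})$. By construction, $\big(y(\log t)+\ep(t),\,b(\log t)-\ep(t)\big)\in A_t$. This means that $(x(t),a(t))\in A$, where
$$x(t):=u(t)+y(\log t)+\ep(t),\qquad a(t):=\frac{b(\log t)-\ep(t)}{t}-u'(t).$$
Finally,
$$x'(t)+a(t)=\frac{(y'+b)(\log t)}{t}+\ep'(t)-\frac{\ep(t)}{t}.$$
The first term is integrable by the change of variable $s=\log t$. The second is the derivative of a bounded germ, and the third is $O(t^{-1-\delta})$. Take $u_0:=u$.
\end{proof}

\begin{proof}[Proof of Result 3$(i)$]
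Apply Theorem \ref{curve} to the graph of $\Id-T$. Then $a=x-T(x)$, so $x$ is an almost invariant curve of $T$. Set $U(t):=\sum_{r=0}^du_r(\ell_r(t))$ and use Lemma \ref{track}.
\end{proof}

\paragraph{Back to Example \ref{ex}.} The formula for $\Psi$ in Section \ref{sec:tight} shows that one can take $u_0(t)=(t,0,0)$. Where $y^2-y^3$ is large, the derived operator is the map
$$y\mapsto\Big(0,\ 1,\ 2+\frac1{y^2-y^3}\Big).$$
For it one can take $u_1(t)=(0,-t,-2t)$. The next derived operator is the constant map $(0,0,1)$, whose invariant lines give $u_2(t)=(0,0,-t)$.

\section{The bounded part of the expansion}

From now on the norm is the sup-norm, and $p$ is the integer of Theorem \ref{period}. After an almost invariant curve has been subtracted, the remainder obeys a recursion which depends on time. We therefore consider a family of nonexpansive maps of $\R^n$ of the form
\begin{equation}\label{family}
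S_t(y)=F(\ell_0(t),\dots,\ell_r(t),y),\qquad F\text{ semi-algebraic}.
\end{equation}

\subsection{Finitely many time scales}

For $\la>0$ and $y\in\R^n$, let $G_t(\la,y)$ be the unique solution $a$ of
$$a-S_t(a)=\la(y-a),$$
that is, the fixed point of the contraction $a\mapsto(S_t(a)+\la y)/(1+\la)$. It is continuous in $\la$ and nonexpansive in $y$. Set $f_t(\la,y):=\|G_t(\la,y)-y\|$. Informally, this measures how far $S_t$ moves $y$ in about $1/\la$ steps. From $(1+\la)(a-y)=S_t(a)-y$ we get
\begin{equation}\label{fbound}
f_t(\la,y)\leq\|S_t(y)-y\|/\la.
\end{equation}
If $\la$ is a positive germ, then $t\mapsto G_t(\la(t),y)$ is a germ, and we set
$$f(\la,y):=\lim_{t\to\infty}f_t(\la(t),y)\in[0,+\infty].$$
The function $f(\la,\cdot)$ is either identically $+\infty$, or finite and $2$-Lipschitz.

Two positive germs have the same \emph{scale} if their ratio has a finite nonzero limit. Scales are totally ordered in the obvious way.

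\begin{lemma}\label{scales}
There is a finite set $\Lambda$ of scales with the following property. If $\la$ is a positive germ, $y\in\R^n$ and $0<\alpha<\beta<f(\la,y)$, then there is a germ $\mu\geq\la$, with scale in $\Lambda$, such that $\alpha<f(\mu,y)<\beta$.
\end{lemma}

\begin{proof}
For real $\mu>0$, the number $\phi=f_t(\mu,y)$ is a semi-algebraic function of $(\ell_0(t),\dots,\ell_r(t),\mu,y)$. By $(S3)$ it satisfies an equation
$$\sum\nolimits_i\mu^i\,P_i(t;y,\phi)=0.$$
Here $i$ ranges over a finite nonempty set, and each $P_i$ is a polynomial in $(y,\phi)$ whose coefficients are polynomials in $\ell_0,\dots,\ell_r$, not all zero. Let the positive germ $\kappa_i$ be the largest absolute value of these coefficients. Then $P_i/\kappa_i$ converges to a nonzero real polynomial $\bar P_i(y,\phi)$. Set $\bar P:=\prod_i\bar P_i$, and let $\Lambda$ consist of the scales of $(\kappa_i/\kappa_j)^{1/(j-i)}$ for $i<j$.

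If the scale of a positive germ $\mu$ is not in $\Lambda$, the germs $\kappa_i\mu^i$ have distinct scales. Dividing the equation by the largest of them, we obtain
\begin{equation}\label{generic}
\bar P\big(\bar y,f(\mu,\bar y)\big)=0\qquad\text{whenever }f(\mu,\bar y)<\infty.
\end{equation}

Now let $\la,y,\alpha,\beta$ be as in the statement. Choose $(\bar y,\phi)$ with $\bar P(\bar y,\phi)\neq0$ and
$$\alpha+2\|\bar y-y\|<\phi<\beta-2\|\bar y-y\|.$$
Then $f_t(\la(t),\bar y)>\phi$ for large $t$. By continuity and \eqref{fbound}, there is a least $\mu(t)\geq\la(t)$ with $f_t(\mu(t),\bar y)=\phi$. By $(S1)$, $\mu$ is a germ. As $f(\mu,\bar y)=\phi$, its scale lies in $\Lambda$ by \eqref{generic}, and $\alpha<f(\mu,y)<\beta$.
\end{proof}

\subsection{Convergence of the remainder}\label{sec:conv}

\begin{proposition}\label{conv}
Let $(y_m)$ be a bounded sequence in $\R^n$ such that
$$y_{m+1}=S_{pm}(y_m)+e_m,\qquad\sum\nolimits_m\|e_m\|<\infty,\qquad y_{m+1}-y_m\to0.$$
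Then $(y_m)$ converges. Moreover, for every $\ep>0$ there is a bounded germ $a$ such that $a(t)-S_t(a(t))$ is integrable and $\|\lim a-\lim y_m\|<\ep$.
\end{proposition}

\begin{proof}
Let $\Om$ be the compact set of accumulation points of $(y_m)$.

\emph{Step 1: choice of a scale.} Call a scale in $\Lambda$ \emph{active} if $0<f(\mu,y)<\infty$ for some germ $\mu$ of that scale and some $y\in\Om$. If no scale is active, Lemma \ref{scales} shows that $f(\mu,y)=0$ for all positive germs $\mu$ and all $y\in\Om$, and we set $\la(t):=t^{-2}$. Otherwise we take a germ $\la$ of the largest active scale and a point $y^*\in\Om$ with
\begin{equation}\label{active}
0<f(\la,y^*)<\infty.
\end{equation}
In both cases $f(\la,\cdot)$ is finite.

\emph{Step 2: the limit operator.} Let $B$ be the set of limits of bounded germs $(a(t),b(t))$ satisfying
\begin{equation}\label{ab}
a(t)-S_t(a(t))=\la(t)\,b(t).
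\end{equation}
It is accretive, because the graph of each $(\Id-S_t)/\la(t)$ is. For any $y\in\R^n$, the germs $a(t)=G_t(\la(t),y)$ and $b(t)=y-a(t)$ are bounded and satisfy \eqref{ab}. Their limit is a point
\begin{equation}\label{point}
(a,b)\in B\qquad\text{with}\qquad a+b=y,\quad\|y-a\|=f(\la,y).
\end{equation}
Hence $B$ is m-accretive.

We claim that $\Om$ lies in the closure of the domain of $B$. Let $y\in\Om$. If $f(\la,y)=0$, use \eqref{point}. Otherwise, for each small $\beta>0$, Lemma \ref{scales} gives a germ $\mu\geq\la$ with scale in $\Lambda$ and $\beta/2<f(\mu,y)<\beta$. This scale is active, so it is the scale of $\la$. The germs $a(t)=G_t(\mu(t),y)$ and $b=(\mu/\la)(y-a)$ are then bounded and satisfy \eqref{ab}. Since $\|\lim a-y\|<\beta$, the claim follows.

\emph{Step 3: a discrete form of \eqref{traj}.} Let $(a,b)\in B$. Write $a_m,b_m$ for the values at $t=pm$ of germs as in \eqref{ab} which tend to $(a,b)$, and write $\la_m:=\la(pm)$. Since $S_{pm}(a_m)=a_m-\la_mb_m$,
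$$\|y_{m+1}-a_m+\la_mb_m\|\leq\|y_m-a_m\|+\|e_m\|.$$
For any vector $v$ and any $\rho>0$, convexity of the norm gives
$$\|v\|-\|v+\la_mb_m\|\leq\frac{\la_m}\rho\big(\|v-\rho b_m\|-\|v\|\big).$$
Taking $v=y_{m+1}-a_m$, we obtain
\begin{equation}\label{key}
\|y_{m+1}-a_{m+1}\|-\|y_m-a_m\|\leq\frac{\la_m}\rho\big(\|y_{m+1}-a_m-\rho b_m\|-\|y_{m+1}-a_m\|\big)+\eta_m,
\end{equation}
where $\eta_m:=\|e_m\|+\|a_{m+1}-a_m\|$. The sequence $(\eta_m)$ is summable, because the coordinates of $a_m$ are bounded and eventually monotone.

Let $\theta_m$ be the partial sums of the $\la_m$, so that $\theta_{m+1}-\theta_m=\la_m$. We claim that
\begin{equation}\label{equi}
\text{if }m'\geq m\to\infty\text{ and }\theta_{m'}-\theta_m\to0,\text{ then }y_{m'}-y_m\to0.
\end{equation}
Passing to a subsequence, assume that $y_m\to y\in\Om$. The right-hand side of \eqref{key} is at most $\la_m\|b_m\|+\eta_m$. Summing from $m$ to $m'-1$ gives $\limsup\|y_{m'}-a\|\leq\|y-a\|$. By Step 2, $a$ can be taken arbitrarily close to $y$. This proves \eqref{equi}.

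If $\la$ is integrable, then $(\theta_m)$ converges, and $(y_m)$ is a Cauchy sequence by \eqref{equi}. The second assertion then follows from Step 2 and \eqref{ab}. So it suffices to prove that $\la$ is integrable.

\emph{Step 4: $\la$ is integrable.} Suppose not. Then \eqref{active} holds and $\theta_m\to\infty$. Along a subsequence on which $y_m\to y^*$, the assumptions give $S_{pm}(y^*)\to y^*$. Since $S_t(y^*)$ is a germ, $S_t(y^*)\to y^*$. By \eqref{fbound} and \eqref{active}, it follows that $\la(t)\to0$.

Let $Y$ be the piecewise affine function with $Y(\theta_m)=y_m$. It is bounded, and it is uniformly continuous by \eqref{equi} and because $\la_m\to0$. Let $\mathcal Y$ be the set of locally uniform limits on $\R$ of the translates $Y(\theta+\cdot)$, along sequences $\theta\to\infty$. Its elements are continuous curves in $\Om$, and it is stable under translation of time. By the Arzel\`a--Ascoli theorem, every point of $\Om$ is $y(0)$ for some $y\in\mathcal Y$.

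Sum \eqref{key} over the indices $m$ with $\theta+s_1\leq\theta_m<\theta+s_2$, and let $\theta\to\infty$ along a sequence defining $y\in\mathcal Y$. The left-hand side telescopes, the contribution of the $\eta_m$ vanishes, and what remains on the right is a Riemann sum with vanishing mesh. In the limit we get \eqref{traj}. Thus each $y\in\mathcal Y$ is a trajectory of $B$.

By Theorem \ref{benilan}, for each $s>0$ the rule $y(0)\mapsto y(s)$, $y\in\mathcal Y$, defines a nonexpansive map from $\Om$ to itself. It is onto, since it sends $y(-s)$ to $y(0)$. By Remark \ref{onto}, $y(ps)=y(0)$. As $s>0$ is arbitrary, the constant curve equal to $y^*$ is a trajectory of $B$.

Apply \eqref{traj} to this curve, with $\rho=1$, $s_1=0$, $s_2=1$ and the point \eqref{point} associated with $y^*$. This gives $0\leq-f(\la,y^*)$, contradicting \eqref{active}.
\end{proof}

\subsection{Consequences: the expansion of the values}\label{sec:end}

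\begin{proof}[Proof of Result 3$(ii)$]
Let $x$ be the almost invariant curve of $T$ given by Theorem \ref{curve}. The sequence $w_N:=T^N(z)-x(N)$ is bounded. Define
$$T_\infty(y):=\lim_{t\to\infty}\big(T(x(t)+y)-x(t)-x'(t)\big).$$
The expression in brackets is a germ, is nonexpansive in $y$, and tends to $0$ for $y=0$. So the limit exists, uniformly on compact sets, and $T_\infty$ is nonexpansive. By \eqref{taylor},
\begin{equation}\label{wN}
w_{N+1}-T_\infty(w_N)\to0.
\end{equation}
Hence $T_\infty$ maps the set of accumulation points of $(w_N)$ onto itself. By Remark \ref{onto}, $T_\infty^p$ is the identity on this set. Together with \eqref{wN}, this gives $w_{N+p}-w_N\to0$.

Now set
\begin{equation}\label{St}
y_m:=w_{pm},\qquad S_t(y):=T^p(x(t)+y)-x(t)-p\,x'(t).
\end{equation}
The maps $S_t$ are nonexpansive and of the form \eqref{family}. We have $y_{m+1}=S_{pm}(y_m)+e_m$ with $e_m=x(pm)+p\,x'(pm)-x(pm+p)$, and $\sum_m\|e_m\|<\infty$ by \eqref{taylor}. By Proposition \ref{conv}, $y_m$ converges to some $y_\infty$, and $T_\infty^p(y_\infty)=y_\infty$. By \eqref{wN}, $w_N=T_\infty^N(y_\infty)+o(1)$. Finally, the bounded germ $x-U$ has a limit $c$. The result holds with the periodic sequence $\pi_N:=c+T_\infty^N(y_\infty)$.
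\end{proof}

\begin{proof}[Proof of \eqref{main} and of the bound on the period]
Take $T=\Psi$ and $z=0$. The graph $A$ of $\Id-\Psi$ satisfies $(\ind,0)\in E(A)$, so $d\leq n-1$ in Theorem \ref{curve}. The map $T_\infty$ is a limit of topical maps, hence topical, and Theorem \ref{period}$(ii)$ bounds the period.
\end{proof}

The functions $\ell_r^{\,\ga}$ are unbounded and have distinct orders of growth, so the expansion is unique. The last assertion of Result 1 is proved in Section \ref{sec:algo}.

\section{Concluding remarks}

\subsection{Tightness of the expansion}\label{sec:tight}

\paragraph{All the logarithms occur.} We prove Result 2$(i)$ with a game which extends Example \ref{ex}. State $1$ is absorbing with payoff $1$. In each state $2\leq k\leq n$ both players have the actions $0,\dots,k-1$. Set $\omega_0=0$, $\omega_i=2$ for $1\leq i\leq k-2$, and $\omega_{k-1}=1$; these weights depend on $k$. The payoff is
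$$g(k,i,j):=-\omega_i-\ind_{\{j=i+1\}}.$$
If $i=j\geq1$ the game moves to state $i$. Otherwise it stays in state $k$.

\begin{proposition}\label{depth}
In this game $V_N^1=N$ and, for $2\leq k\leq n$,
$$V_N^k=-2\big(\ell_1(N)+\dots+\ell_{k-2}(N)\big)-\ell_{k-1}(N)+O(1).$$
\end{proposition}

\begin{proof}
Fix $k\geq2$ and $z\in\R^n$ such that the numbers $a_i:=z^i-z^k$, $1\leq i<k$, are large. Then $\Psi(z)^k-z^k$ is the value of the matrix with entries $-\omega_i-\ind_{\{j=i+1\}}+a_i\ind_{\{i=j\geq1\}}$. Set
$$\xi_0:=1,\qquad\xi_i:=\frac1{a_1\cdots a_i},\qquad w:=-\frac{\sum_i\omega_i\xi_i}{\sum_i\xi_i}.$$
Since $a_j\xi_j=\xi_{j-1}$, the mixed action proportional to $\xi$ yields $w$ against every column. For Player 2, set $\eta_k:=0$, then $\eta_i:=(w+\omega_i+\eta_{i+1})/a_i$ for $i=k-1,\dots,1$, and $\eta_0:=1-\sum_{i\geq1}\eta_i$. This is a probability vector, because $w$ is small and the $a_i$ are large. It yields $w$ against each row $i\geq1$. It also yields $w$ against the mixed action proportional to $\xi$, hence against row $0$. So $\Psi(z)^k-z^k=w$.

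Now take $z=x(t)$, where $x^1:=t$ and $x^k:=-2(\ell_1+\dots+\ell_{k-2})-\ell_{k-1}$ for $k\geq2$. In state $k$ we have $a_i=\ell_{i-1}+O(\ell_i)$. Since $\ell_i'=1/(\ell_0\cdots\ell_{i-1})$,
$$\xi_i=\ell_i'+O\big(\ell_i'\,\ell_i\,e^{-\ell_i}\big),\qquad1\leq i<k,$$
and the error is integrable. Also $\sum_i\xi_i=1+O(1/t)$. So $w$ differs from $-\sum_{i\geq1}\omega_i\ell_i'=(x^k)'$ by an integrable germ. Thus $x$ is an almost invariant curve of $\Psi$, and Lemma \ref{track} applies.
\end{proof}

\paragraph{All the expansions occur.} Call a real germ $h$ \emph{realisable} if $V_N^k=h(N)+O(1)$ for some state $k$ of some game. Realisable germs form a vector space. Indeed, one can multiply the payoffs by a nonnegative constant, or change their sign and exchange the players. One can also add a state from which a fair coin selects one of two games; the delay of one stage only costs $O(1)$. By Proposition \ref{depth} and induction on $r$, every $\ell_r$ is realisable. The next lemma is proved in the Appendix.

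\begin{lemma}\label{powers}
For all integers $r\geq0$ and $1\leq d<M$, some germ of the form $\ell_r^{\,d/M}+\sum_{1\leq i<d}c_i\,\ell_r^{\,i/M}$, with $c_i\in\R$, is realisable.
\end{lemma}

\begin{proof}[Proof of Result 2$(ii)$]
By Lemma \ref{powers} and induction on $d$, each $\ell_r^{\,d/M}$ is realisable. Hence $h$ is realisable. By \eqref{main}, a game realising $h$ satisfies $V_N^k=h(N)+\pi'_N+o(1)$ for some periodic $(\pi_N')$. Let $\zeta:=\pi-\pi'$. Add $\zeta_1$ to the payoff at stage $1$, and $\zeta_m-\zeta_{m-1}$ at each stage $m\geq2$. These amounts are eventually periodic in $m$, so it suffices to add a finite deterministic counter to the state. The $N$-stage value increases by $\zeta_N$.
\end{proof}

\paragraph{The period.} The bound in Result 1 is attained, by an example of Gunawardena and Sparrow (see \cite{LS}) which can be written as a game. For $n\geq2$, list the sets of $\lfloor n/2\rfloor$ states cyclically as $C_0,C_1,\dots$. In state $k$, Player 1 picks $i$ such that $k\in C_{i+1}$, and Player 2 picks one element in each of the sets. The next state $l$ is the element picked in $C_i$, and the payoff is $\ind_{C_0}(l)-\ind_{C_0}(k)$. By induction, $V_N=\ind_{C_N}-\ind_{C_0}$.

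\subsection{Computing the exact coefficients}\label{sec:algo}

Suppose that the data are rational. The graph $A$ of $\Id-\Psi$ is then given by a first-order formula with real algebraic coefficients. For such formulas quantifiers can be eliminated effectively, and an algebraic solution can be computed whenever a solution exists \cite{BPR}. Proceed as follows.
\begin{enumerate}
\item Decide whether $A$ has an invariant line. If so, compute one with algebraic direction $\chi$, output $t\chi$ and stop.
\item Otherwise, run the construction of Proposition \ref{first}. The stopping test is a first-order sentence. The exponent $\ga_m$ is found by enumerating the rationals $\ga$ and testing whether $t^{-\ga}(R_t(w_m)-u_m)$ has a finite nonzero limit. The vector $c_m$ is the unique solution of a first-order formula, so it is algebraic and computable.
\item Output the resulting $u$, compute a formula for $A^\sharp$, and return to Step 1 with $A^\sharp$ in place of $A$.
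\end{enumerate}
Step 2 terminates by the proof of Proposition \ref{first}, and there are at most $n$ rounds by Lemma \ref{dim}. The outputs are the Puiseux polynomials of Theorem \ref{curve}. This completes the proof of Result 1.

\begin{remark}
We do not bound the running time of this algorithm, the integer $M$, or the speed at which the error in \eqref{main} vanishes. The algorithm does not compute $(\pi_N)$.
\end{remark}

\subsection{Strategies with a small total loss}\label{sec:strat}

A \emph{rule} for Player 1 is a sequence $(\sigma_N)_{N\geq0}$ in $\prod_k\Delta(I^k)$, where $\Delta(I^k)$ is the set of mixed actions in state $k$. It prescribes $\sigma_N$ when $N$ stages remain after the current one. Nearly optimal rules can be described by finitely many germs.

\begin{proposition}
For every $\ep>0$ there is a rule which guarantees the total payoff $V_N^k-\ep$ for every horizon $N$ and every initial state $k$, and there are germs $h_0,\dots,h_{p-1}$ such that this rule satisfies $\sigma_{pm+i}=h_i(pm)$ for all $0\leq i<p$ and all large $m$.
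\end{proposition}

\begin{proof}
Use the notation \eqref{St} with $T=\Psi$ and $z=0$. Let $a$ be given by Proposition \ref{conv} for $\ep/3$, and set $W_{pm+i}:=\Psi^i\big(x(pm)+a(pm)\big)$ for $0\leq i<p$. For large $N$ we have $\|W_N-V_N\|<\ep/3$. The number $d_N:=\|\Psi(W_N)-W_{N+1}\|$ vanishes unless $N+1=p(m+1)$, in which case it equals $\|S_{pm}(a(pm))+e_m-a(pm+p)\|$. Hence $(d_N)$ is summable.

Redefine $W_N:=V_N$ for $N<N_0$. If $N_0$ is large, then $\|W_N-V_N\|<\ep/3$ for all $N$, and $\sum_{N\geq0}d_N<2\ep/3$. Let $\sigma_N$ consist of the lexicographically smallest optimal mixed actions in the matrix games defining $\Psi(W_N)$. This is a semi-algebraic function of $W_N$, which provides the germs $h_i$. By induction on $N$, the rule guarantees $W_N^k-(d_0+\dots+d_{N-1})\geq V_N^k-\ep$.
\end{proof}

\section{Appendix: Proof of Lemma \ref{powers}}

Set $\ga:=d/M$, and $\epsilon_i:=\lfloor i\ga\rfloor-\lfloor(i-1)\ga\rfloor\in\{0,1\}$ for $i\in\Z/M\Z$. These numbers add up to $d$, and any $m$ consecutive ones add up to less than $m\ga+1$.

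\paragraph{The game.} Take a game and a state, called the \emph{input}, which realise $\ell_r$. If $r=0$, take a single absorbing state with payoff $1$. Let $X$ be the input coordinate of an almost invariant curve of this game. Then $X=\ell_r+O(1)$ by Lemma \ref{track}, and for $r=0$ we take $X=t$.

Add an absorbing state with payoff $0$, and a \emph{new state} in which both action sets are $\Z/M\Z$. In the new state, the pair $(i,j)$ has the following effect.
\begin{itemize}
\item If $j=i$ and $\epsilon_i=1$, the payoff is $0$ and the game moves to the input.
\item If $j=i$ and $\epsilon_i=0$, the payoff is $1$ and the state does not change.
\item If $j=i+1$, the payoff is $0$ and the game moves to the absorbing state with payoff $0$.
\item Otherwise, the payoff is $0$ and the state does not change.
\end{itemize}

Let $z$ have coordinates $X$, $0$ and $x$ at these three states, with $0<x<X$. The new coordinate of $\Psi(z)-z$ is the value of the matrix $C$ with entries $C_{ii}=\alpha_i:=(X-x)^{\epsilon_i}$, $C_{i,i+1}=-x$, and zero elsewhere. Its determinant is $(X-x)^d-x^M$. Multiplying by $C$, one checks that the entry $(i,i+l)$ of its adjugate is
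$$x^l\prod_{j\notin\{i,\dots,i+l\}}\alpha_j,\qquad0\leq l<M.$$
All cofactors are thus positive, and their normalised row and column sums are equalising strategies. So the formula of Shapley and Snow \cite{SS} applies to the whole matrix:
$$\val(C)=\varphi(X,x):=\frac{(X-x)^d-x^M}{\Sigma(X,x)},$$
where $\Sigma$ is the sum of the cofactors. Each cofactor has the form $x^l(X-x)^e$ with $e<(M-1-l)\ga+1$, that is,
\begin{equation}\label{weight}
l\ga+e<d+1-\ga.
\end{equation}
Note that $\Sigma\geq1$ when $x\geq1$ and $X-x\geq1$.

By Lemma \ref{track}, it suffices to find a germ $x$ which has the required form up to $O(1)$ and such that $x'-\varphi(X,x)$ is integrable.

\paragraph{The case $r=0$.} Put $\tau:=t^{-1/M}$ and look for $x=t^\ga\xi(\tau)$, where $\xi=1+\xi_1\tau+\xi_2\tau^2+\cdots$ is a polynomial. Then
$$x'=t^{\ga-1}\big(\ga\xi-\tau\xi'/M\big),\qquad X-x=t\,(1-\tau^{M-d}\xi).$$
By \eqref{weight}, each exponent $l\ga+e+\ga-1-d$ is a negative multiple of $1/M$. Hence there is a polynomial $P$, independent of $\xi$, such that
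$$t^{-d}\,\Sigma(X,x)\,\big(x'-\varphi(X,x)\big)=\xi^M-1+\tau\,P(\tau,\xi,\tau\xi').$$
The right-hand side has no constant term. For $i\geq1$, its coefficient of $\tau^i$ is $M\xi_i$ plus a polynomial in $\xi_1,\dots,\xi_{i-1}$. Choose the $\xi_i$ successively so that these coefficients vanish for $i\leq M(d+2)$, and set the others to zero. Then $x'-\varphi(X,x)=O(t^{-2})$, and $x$ has the required form up to $O(1)$.

\paragraph{The case $r\geq1$.} Let the germ $x_0$ be the unique solution in $(0,X)$ of $x_0^M=(X-x_0)^d$. Writing $x_0=X^\ga\xi$ and $\tau=X^{-1/M}$, this equation becomes $\xi^M=(1-\tau^{M-d}\xi)^d$. By the implicit function theorem, $\xi$ is an analytic function of $\tau$ near $0$, with $\xi(0)=1$. Since $X=\ell_r+O(1)$, the germ $x_0$ has the required form up to $O(1)$. In particular $x_0=O(\log t)$. The germ $t\,x_0'$ therefore has a finite limit, and $x_0'=O(1/t)$.

The numerator of $\varphi(X,x)$ is at least $1$ at $x=x_0-1$ and at most $-1$ at $x=x_0+1$. At both points the denominator is bounded by a power of $\log t$. Hence, for large $t$,
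$$\varphi(X,x_0-1)>x_0'>\varphi(X,x_0+1).$$
Let $x$ be the least point of $[x_0-1,x_0+1]$ with $\varphi(X,x)=x_0'$. It is a germ, and $x'-\varphi(X,x)=(x-x_0)'$ is the derivative of a bounded germ, hence integrable. \qed

\end{document}
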